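\documentclass[12pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gen}{\mathrm{Gen}}
\newcommand{\Conn}{\mathrm{Conn}}
\newcommand{\Stcon}{\mathrm{Stcon}}

\begin{document}

\title{On Depth and Symmetric Space in Monotone Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Paterson and Valiant (1976) showed that a circuit of size $N$ can be replaced by one of depth $O(N/\log N)$, and the same holds for monotone circuits. We prove that for monotone circuits this is optimal. Some monotone circuits of size $N$ require monotone depth $\Omega(N/\log N)$, and even monotone switching networks of size $2^{\Omega(N/\log N)}$. The proof closes a set of derivations under zigzags, and embeds it at random into a domain that is larger only by a constant factor. It also shows that polynomial-size monotone switching networks cannot simulate polynomial-size monotone circuits of any width that tends to infinity. This answers a question of Potechin about the two definitions of monotone logarithmic space.

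In the second part of the paper, we find the leading constant in the Karchmer--Wigderson theorem for directed graphs: the monotone depth of directed $st$-connectivity on $n$ vertices is $(\frac12+o(1))\log_2^2 n$, and its monotone formula size is $n^{(1/2+o(1))\log_2 n}$.
\end{abstract}

\section{Introduction}

The size of a Boolean circuit measures sequential time, and its depth measures parallel time. A basic problem is to decide how far the depth of a computation can be reduced below its size. Paterson and Valiant \cite{PV} proved that size $N$ can always be traded for depth $O(N/\log N)$. For general circuits, a matching lower bound is far out of reach. The upper bound also holds for \emph{monotone} circuits, where strong lower bounds are available, so there one can ask for the exact answer.

The known lower bounds have approached $N/\log N$ in several steps. Karchmer and Wigderson \cite{KW} proved that $st$-connectivity needs monotone depth $\Omega(\log^2 N)$. Raz and McKenzie \cite{RM} obtained $N^{\Omega(1)}$, and G\"o\"os and Pitassi \cite{GP} obtained $\Omega(\sqrt N)$. The best bound we know of is $N/(\log N)^{O(1)}$, which follows from the lifting theorem of de Rezende, Meir, Nordstr\"om, Pitassi, Robere and Vinyals \cite{dR}. These results start from a small hard pattern, and replace each of its elements by a \emph{gadget} with several copies of that element. The remaining loss comes from the gadget. The theorem of \cite{dR} needs a gadget whose rank is at least the size of the pattern divided by its hardness, and for the patterns that describe circuits this ratio is unbounded. Gadgets of constant size were available only for a weaker measure of hardness \cite{GP}, or for patterns of linear hardness, which give functions in $\mathsf{NP}$ \cite{PR}.

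We prove a lower bound that holds for every circuit-like pattern with gadgets of constant size (Theorem~\ref{main}). It follows that the \emph{Paterson--Valiant bound is optimal for monotone circuits} (Theorem~\ref{sizedepth}). The lower bound applies even to \emph{monotone switching networks}, the undirected analogue of monotone branching programs. The logarithm of the size of such a network measures symmetric space. Without monotonicity the situation is quite different, since Williams \cite{Wil} showed that space $\sqrt N(\log N)^{O(1)}$ is enough to evaluate a circuit of size $N$.

Small gadgets also give lower bounds for narrow computations. Grigni and Sipser \cite{GS92} defined monotone $\mathsf L$ by monotone circuits of polynomial size and logarithmic width. Potechin \cite{Pot} defined it by monotone switching networks of polynomial size, and left open how the two classes are related. The extension of \cite{KW} given in \cite{GS92} places undirected connectivity outside the first class, so what is missing is whether networks can simulate narrow circuits. We show that they cannot, as soon as the width tends to infinity (Corollary~\ref{width}). For width $\omega(\sqrt{\log n})$ it appears that such a separation can also be extracted from \cite{dR}, using a gadget of rank exponential in the width. That route gives nothing for narrower circuits.

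Our proof has parallels with two ideas in the work of Egri \cite{Egri} on constraint satisfaction, from which we take the term ``zigzag''. The first is that a symmetric program cannot tell a derivation from its \emph{zigzags}, in which rules are applied both forwards and backwards. Collecting everything that occurs in some zigzag therefore gives an invariant of the program. The second is to give every element of a pattern its own interval of copies, and to run the program on all the resulting embeddings. A small program cannot remember where many of the elements went. In \cite{Egri} the second idea is applied to read-once programs, through the Erd\H os--Ko--Rado theorem, and the intervals have to be very long. In our proof, the corresponding step uses Parseval's identity. This needs no read-once assumption, and it works with $20$ copies of each element.

Several ingredients have appeared before. Our zigzags are plays of Bennett's reversible pebble game \cite{Ben}, whose relevance to switching networks was discovered by Potechin \cite{Pot} and developed in \cite{CP}. The use of Fourier analysis on the nodes of a network is also due to Potechin. The linear functional that we build from zigzags is the one used for Nullstellensatz lower bounds in \cite{dR}; see also \cite{BP,RPRC}. The signed embeddings, and the computation of their norm, come from Sherstov's pattern matrix method \cite{She}. What is new is the way these are put together. The rank arguments of \cite{RPRC,PR,dR} pay for the \emph{number} of sets on the boundary of the zigzag closure. We pay only for the \emph{largest} of certain weighted moments of the functional, and this does not depend on the size of the pattern.

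In the second part of the paper, we turn to directed $st$-connectivity on $n$ vertices. Its monotone depth is $\Theta(\log^2 n)$ \cite{KW}, and its monotone switching networks have size $n^{\Theta(\log n)}$ \cite{Pot}. The constants in these results were not known. An argument on graphs with $\ell$ layers of $n/\ell$ vertices cannot give more than $(\frac14+o(1))\log^2 n$, because repeated halving achieves that depth on such graphs. By letting all elements of the pattern share one pool of copies, we show that the constant for depth and for formula size is exactly $\frac12$ (Theorem~\ref{stcon}). It is also $\frac12$ for switching networks whose accepting paths have length $n^{o(\log n)}$. For unrestricted networks we do not determine the constant, and show only that it lies between $\frac14$ and $\frac12$.

\section{Preliminaries}

\subsection{Basic Definitions}

Logarithms are to base $2$, and $[k]=\{1,\dots,k\}$. A \emph{monotone circuit} is built from variables and constants with AND and OR gates of fan-in two. Its \emph{size} is the number of gates. It has \emph{width} $w$ if its gates are arranged in layers of at most $w$ gates, and each gate reads only variables, constants, and gates of the previous layer. The \emph{size} of a monotone formula is the number of leaves labeled by variables. A circuit of depth $D$ unfolds into a formula of size at most $2^D$.

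\begin{defn}[Switching Network]
A \emph{monotone switching network} is an undirected multigraph with two distinguished nodes $\mathsf{in}$ and $\mathsf{out}$, in which some edges are labeled by variables. An input \emph{opens} the unlabeled edges and the edges whose label has value $1$. It is \emph{accepted} if some path of open edges joins $\mathsf{in}$ to $\mathsf{out}$. The \emph{size} of the network is the number of labeled edges. Its \emph{length} is the least $T$ such that every accepted input has such a path with at most $T$ labeled edges.
\end{defn}

The length of a network is at most its size. Series and parallel composition turn a formula into a network of the same size. A network with $q$ nodes and $n$ variables needs at most $q^2n$ labeled edges, so counting nodes instead of edges would not change which functions have networks of polynomial size.

In the \emph{Karchmer--Wigderson game} of a monotone function $f$, one player holds an accepted input $X$ and the other holds a rejected input $Y$. They must find a variable that is $1$ in $X$ and $0$ in $Y$.

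\begin{thm}[\cite{KW}]\label{kw}
The monotone depth of $f$ equals the deterministic communication complexity of this game. A monotone formula of size $L$ for $f$ yields a partition of $f^{-1}(1)\times f^{-1}(0)$ into at most $L$ rectangles $A_e\times B_e$, each with a variable $x_e$ that is $1$ throughout $A_e$ and $0$ throughout $B_e$.
\end{thm}

\subsection{Patterns and Generation Problems}

A \emph{pattern} is a finite directed acyclic graph $G$ with a distinguished sink $\tau$. We write $P(v)$ for the set of predecessors of a vertex $v$, $\Delta$ for the maximum indegree, and $U$ for $V(G)\setminus\{\tau\}$.

\begin{defn}[Generation Problem]
Give every vertex of $G$ its own set of $k$ \emph{copies}. A \emph{rule for $v$} consists of one copy of each vertex in $P(v)$, called the premises, and one copy of $v$, called the conclusion. The function $\Gen_{G,k}$ has one variable for each rule. It accepts if some copy of $\tau$ can be derived using the rules whose variables are $1$.
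\end{defn}

Evaluating the copies in topological order gives a monotone circuit of size $O((\Delta+1)k^{\Delta+1}|V(G)|)$ for $\Gen_{G,k}$.

For example, let $G$ be the directed path $1\to2\to\dots\to\ell$ with $\tau=\ell$. The rules are then the arcs of a digraph with a source followed by $\ell$ layers of $k$ vertices, and the problem is whether the last layer can be reached from the source. We denote this function by $\Conn_{k,\ell}$.

\subsection{Decompositions}

The following notion lets us treat formulas and networks together. Fix a monotone function $f$, a random accepted input $X$, and an independent random rejected input $Y$.

\begin{defn}[Decomposition]
A \emph{decomposition} of $f$ is a finite family of triples $(x_e,\varphi_e,\psi_e)$, where $x_e$ is a variable, $\varphi_e:f^{-1}(1)\to\mathbb R$ and $\psi_e:f^{-1}(0)\to\mathbb R$, such that
\begin{enumerate}
\item $\varphi_e$ vanishes on the inputs with $x_e=0$, and $\psi_e$ vanishes on the inputs with $x_e=1$;
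\item $\sum_e\varphi_e(X')\psi_e(Y')=1$ for every accepted $X'$ and every rejected $Y'$.
\end{enumerate}
Its \emph{weight} is $\sum_e\|\varphi_e\|\,\|\psi_e\|$, where $\|\varphi\|^2=\E\,\varphi(X)^2$ and $\|\psi\|^2=\E\,\psi(Y)^2$.
\end{defn}

\begin{prop}\label{decomp}
A monotone formula of size $L$ for $f$ gives a decomposition of weight at most $\sqrt L$. A monotone switching network of size $M$ and length $T$ gives one of weight at most $\sqrt{MT}$.
\end{prop}

\begin{proof}
For a formula, let $\varphi_e$ and $\psi_e$ be the indicators of the sets $A_e$ and $B_e$ in Theorem~\ref{kw}. The rectangles form a partition, so $\sum_e\|\varphi_e\|^2\|\psi_e\|^2=1$. The bound follows by Cauchy--Schwarz.

For a network, orient the edges arbitrarily, and let $e$ range over the labeled ones, with $x_e$ the label of $e$. For each accepted $X'$, fix a simple open path from $\mathsf{in}$ to $\mathsf{out}$ with at most $T$ labeled edges. Let $\varphi_e(X')$ be $1$, $-1$ or $0$ according as this path uses $e$ forwards, backwards or not at all. For a rejected $Y'$, let $\rho_u(Y')$ be $1$ if the node $u$ is joined to $\mathsf{in}$ by open edges, and $0$ otherwise. For $e$ oriented from $u$ to $u'$, set $\psi_e=\rho_u-\rho_{u'}$.

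Because the network is undirected, the two ends of an open edge have the same value of $\rho$. This gives property 1, and shows that unlabeled edges contribute nothing to a sum of differences along a path. The sum in property 2 thus telescopes to $\rho_{\mathsf{in}}(Y')-\rho_{\mathsf{out}}(Y')=1$. Finally, $\sum_e\|\varphi_e\|^2\le T$ and $\sum_e\|\psi_e\|^2\le M$, and Cauchy--Schwarz gives the bound.
\end{proof}

\section{On Simulating Monotone Circuits}

\subsection{Definitions}

A derivation in a pattern can be described by the sets of facts that it holds in memory. In a zigzag, the rule for a vertex may be used in either direction.

\begin{defn}[Zigzag]
A \emph{zigzag of width $p$} in a pattern $G$ is a sequence $\emptyset=A_0,A_1,\dots,A_q$ of subsets of $V(G)$, each of size at most $p$, such that consecutive sets differ in a single vertex $v$ and both contain $P(v)$. The step is \emph{forward} if $v$ is added, and \emph{backward} if $v$ is removed. The \emph{zigzag closure} $\cZ_p$ is the family of all sets that occur in some zigzag of width $p$. We say that $G$ is \emph{$p$-resistant} if no member of $\cZ_p$ contains $\tau$.
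\end{defn}

Let $z$ range over $\{0,1\}^U$, and put $z_\tau=0$. We write
\[
z^A=\prod_{u\in A}z_u,\qquad \chi_S(z)=\prod_{u\in S}(2z_u-1),\qquad g_v(z)=z^{P(v)}(1-z_v).
\]
Thus $g_v(z)=1$ when $z$ violates the rule for $v$, and $g_v(z)=0$ otherwise.

Assume that $G$ is $p$-resistant. The monomials $z^A$ with $A\subseteq U$ form a basis of the real functions on $\{0,1\}^U$, so we can define a linear functional $\Lambda$ by
\begin{equation}\label{lambda}
\Lambda(z^A)=\begin{cases}1&\text{if }A\in\cZ_p,\\0&\text{otherwise.}\end{cases}
\end{equation}
By resistance, \eqref{lambda} is also valid when $\tau\in A$, as both sides are then $0$. Note that $\Lambda(1)=1$. For $v\in V(G)$ and $S\subseteq U$, the \emph{moment} $c_{v,S}$ is $\Lambda(\chi_Sg_v)$.

Next we describe how a pattern is embedded into the inputs of a function. Let $I$ be a finite set, and call the elements of $I\times\{1,-1\}$ \emph{points}. An \emph{embedder} is a pair $\pi=(\iota,b)$, where $\iota:U\to I$ is injective and $b\in\{1,-1\}^U$. It sends $u\in U$ to the point $\pi(u)=(\iota(u),b_u)$. A \emph{coloring} is a vector $y\in\{1,-1\}^I$, and it \emph{marks} the points $(i,y_i)$. Let $z(\pi,y)\in\{0,1\}^U$ record which of the points $\pi(u)$ are marked. In other words,
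\begin{equation}\label{marks}
2z(\pi,y)_u-1=b_u\,y_{\iota(u)}.
\end{equation}

\begin{defn}[Embedding Scheme]
An \emph{embedding scheme} of $G$ into a monotone function $f$ consists of a set $I$, a probability distribution on injections $\iota:U\to I$, an accepted input $X_\pi$ for each embedder $\pi$ with $\iota$ in its support, a rejected input $Y_y$ for each coloring $y$, and a set $\Gamma_x\subseteq V(G)$ for each variable $x$. We require that whenever $x$ is $1$ in $X_\pi$, there is a $v\in\Gamma_x$ such that for all $y$,
\[
x\text{ is $0$ in }Y_y\quad\Longrightarrow\quad g_v(z(\pi,y))=1.
\]
\end{defn}

The signs $b$ and the coloring $y$ are always chosen uniformly, and $\iota$, $b$ and $y$ are independent.

\subsection{A Lower Bound from Zigzags}

The main theorem of this section is the following. The bound does not depend on the number of vertices of $G$.

\begin{thm}\label{main}
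Let $G$ be a $p$-resistant pattern of maximum indegree $\Delta$, let $k\ge20$, and set $m=\lfloor k/2\rfloor$. Every monotone formula for $\Gen_{G,k}$ has size at least $(m/9)^{p-\Delta}$. Every monotone switching network for $\Gen_{G,k}$ of size $M$ and length $T$ satisfies $MT\ge(m/9)^{p-\Delta}$, and therefore $M\ge(m/9)^{(p-\Delta)/2}$.
\end{thm}

The proof uses two lemmas. Lemma~\ref{boundary} says that $\Lambda$ notices a violated rule only on the boundary of the zigzag closure. Lemma~\ref{embed} turns bounds on the moments into lower bounds, and it is used again in Section~\ref{second}.

\begin{lem}\label{boundary}
Let $G$ be $p$-resistant. For each $v\in V(G)$ there is a family $\partial_v$ of subsets of $U$ such that
\[
c_{v,S}=\sum_{A\in\partial_v,\ A\subseteq S}(-1)^{|S\setminus A|}\,2^{|A|}\qquad\text{for all }S\subseteq U,
\]
every $A\in\partial_v$ satisfies $p-\Delta\le|A|\le p$, and $|\partial_v|\le2^\Delta|\cZ_p|$. In particular, $|c_{v,S}|\le3^{|S|}$, and $c_{v,S}=0$ when $|S|<p-\Delta$.
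\end{lem}

\begin{proof}
Let $A\subseteq U$. If $v\in A$, then $z^Ag_v=0$. Otherwise, with $B=A\cup P(v)$, we have
\[
\Lambda(z^Ag_v)=\Lambda(z^B)-\Lambda(z^{B\cup\{v\}}).
\]
If $B\cup\{v\}\in\cZ_p$, then a backward step shows that $B\in\cZ_p$. If $B\in\cZ_p$ and $|B|<p$, then a forward step shows that $B\cup\{v\}\in\cZ_p$. Hence $\Lambda(z^Ag_v)$ is $0$ or $1$, and it can be $1$ only if $B\in\cZ_p$ and $|B|=p$.

Let $\partial_v$ consist of the sets $A$ for which the value is $1$. Each of them is obtained from a member of $\cZ_p$ of size $p$ by deleting a subset of $P(v)$. This gives the bounds on $|A|$ and on $|\partial_v|$. The formula for $c_{v,S}$ follows by expanding $\chi_S=\sum_{A\subseteq S}(-1)^{|S\setminus A|}2^{|A|}z^A$. Finally, $\sum_{A\subseteq S}2^{|A|}=3^{|S|}$.
\end{proof}

\begin{lem}\label{embed}
Fix an embedding scheme of a $p$-resistant pattern $G$ into $f$. Suppose that for every variable $x$ and every $R\subseteq I$,
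\begin{equation}\label{eps}
\sum_{v\in\Gamma_x}\ \sum_{S\subseteq U}c_{v,S}^2\,\Pr[\iota(S)=R]\ \le\ \varepsilon.
\end{equation}
Then every monotone formula for $f$ has size at least $1/\varepsilon$, and every monotone switching network for $f$ of size $M$ and length $T$ satisfies $MT\ge1/\varepsilon$.
\end{lem}

\begin{proof}
Take $X=X_\pi$ and $Y=Y_y$ as the random inputs. By Proposition~\ref{decomp}, it is enough to show that every decomposition $(x_e,\varphi_e,\psi_e)$ has weight at least $1/\sqrt\varepsilon$. We regard $\varphi_e$ as a function of $\pi$, and $\psi_e$ as a function of $y$, with Fourier expansion
\[
\psi_e(y)=\sum_{R\subseteq I}\widehat\psi_e(R)\prod_{i\in R}y_i.
\]

Fix an embedder $\pi=(\iota,b)$. For $z\in\{0,1\}^U$, let $\psi_e^\pi(z)$ be the average of $\psi_e(y)$ over the colorings with $z(\pi,y)=z$. By \eqref{marks}, this condition fixes $y_{\iota(u)}=b_u(2z_u-1)$ for $u\in U$, and leaves the other coordinates uniform. Writing $b^S=\prod_{u\in S}b_u$, we get
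\[
\psi_e^\pi(z)=\sum_{S\subseteq U}\widehat\psi_e(\iota(S))\,b^S\chi_S(z).
\]
Averaging property 2 of the decomposition gives $\sum_e\varphi_e(\pi)\psi_e^\pi(z)=1$ for every $z$. We apply $\Lambda$ to this identity and obtain
\begin{equation}\label{one}
\sum_e\varphi_e(\pi)\,\Lambda(\psi_e^\pi)=1.
\end{equation}

Suppose that $\varphi_e(\pi)\ne0$. Then $x_e$ is $1$ in $X_\pi$, and the scheme provides a vertex $v\in\Gamma_{x_e}$. If $g_v(z)=0$, then $x_e$ is $1$ in $Y_y$ for every $y$ with $z(\pi,y)=z$, and so $\psi_e^\pi(z)=0$. It follows that $\psi_e^\pi=\psi_e^\pi g_v$. Hence $\Lambda(\psi_e^\pi)=F_{e,v}(\pi)$, where for all $e$, $v$ and $\pi$ we define
\[
F_{e,v}(\pi)=\sum_{S\subseteq U}c_{v,S}\,b^S\,\widehat\psi_e(\iota(S)).
\]
Let $F_e(\pi)=\big(\sum_{v\in\Gamma_{x_e}}F_{e,v}(\pi)^2\big)^{1/2}$. By \eqref{one}, $\sum_e|\varphi_e(\pi)|F_e(\pi)\ge1$ for every $\pi$.

Now let $\pi$ be random. The characters $b^S$ are orthonormal and independent of $\iota$, so all cross terms in $\E F_{e,v}^2$ vanish. By \eqref{eps} and Parseval's identity,
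\[
\E F_e^2=\sum_{R\subseteq I}\widehat\psi_e(R)^2\sum_{v\in\Gamma_{x_e}}\sum_{S\subseteq U}c_{v,S}^2\Pr[\iota(S)=R]\le\varepsilon\|\psi_e\|^2.
\]
Cauchy--Schwarz now gives $1\le\sum_e\E\big[|\varphi_e|F_e\big]\le\sqrt\varepsilon\sum_e\|\varphi_e\|\,\|\psi_e\|$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $I=U\times[m]$, and let $\iota(u)=(u,i_u)$, where the $i_u\in[m]$ are uniform and independent. For each $u\in U$, identify the $2m$ points $((u,i),\pm1)$ with distinct copies of $u$. The remaining copies, including all copies of $\tau$, are never marked. Let $\pi(\tau)$ be a fixed copy of $\tau$.

The input $X_\pi$ contains, for each vertex $v$, only the rule with premises $\pi(u)$, $u\in P(v)$, and conclusion $\pi(v)$. It derives $\pi(\tau)$, so it is accepted. The input $Y_y$ contains all rules except those whose premises are all marked and whose conclusion is not. It derives only marked copies, so it is rejected. If $x$ is a rule for $v$, let $\Gamma_x=\{v\}$. When such a rule belongs to $X_\pi$, it is missing from $Y_y$ precisely if $g_v(z(\pi,y))=1$. We therefore have an embedding scheme.

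For a given $R\subseteq I$, the event $\iota(S)=R$ is possible only if $S$ is the projection of $R$ to $U$, and then its probability is at most $m^{-|S|}$. So the sum in \eqref{eps} has at most one nonzero term. By Lemma~\ref{boundary}, such a term has $|S|\ge p-\Delta$ and is at most $(9/m)^{|S|}$. Since $m>9$, we can apply Lemma~\ref{embed} with $\varepsilon=(9/m)^{p-\Delta}$. The last assertion holds because $T\le M$.
\end{proof}

\subsection{Applications}

\subsubsection{Size versus depth and symmetric space}

\begin{thm}\label{sizedepth}
Every function with a monotone circuit of size $N$ has monotone depth $O(N/\log N)$, and hence a monotone switching network of size $2^{O(N/\log N)}$. Conversely, for every sufficiently large $N$ there is a function with a monotone circuit of size at most $N$ that requires monotone depth $\Omega(N/\log N)$ and monotone switching networks of size $2^{\Omega(N/\log N)}$.
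\end{thm}

The first statement is known, and we include its short derivation for completeness. We need two classical results on pebbling. In the \emph{black pebble game}, a pebble may be placed on a vertex when all its predecessors carry pebbles, and a pebble may be removed at any time.

\begin{thm}[Paul, Tarjan and Celoni \cite{PTC}]\label{ptc}
There is a constant $c>0$ such that for every sufficiently large $q$, some directed acyclic graph with at most $q$ vertices and indegree at most $2$ has a vertex that cannot be pebbled with $cq/\log q$ or fewer pebbles in the black pebble game.
\end{thm}

\begin{thm}[Dymond and Tompa \cite{DT}; see \cite{Chan} for this form]\label{dt}
Fix a directed acyclic graph with $q$ vertices and indegree at most $2$. Suppose that an unknown set of vertices is red, and that one red vertex is given. Then a red vertex with no red predecessor can be found by adaptively querying the colors of $O(q/\log q)$ vertices.
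\end{thm}

\begin{proof}[Proof of Theorem~\ref{sizedepth}]
For the upper bound, we play the Karchmer--Wigderson game on inputs $X$ and $Y$. Call a node of the circuit red if it evaluates to $1$ on $X$ and to $0$ on $Y$. The output is red, no constant is red, and every red gate has a red predecessor. A red node with no red predecessor is therefore a variable that solves the game. The color of a node can be found by exchanging two bits, and the circuit has $O(N)$ nodes. Theorems~\ref{dt} and \ref{kw} give depth $O(N/\log N)$.

For the lower bound, take the graph of Theorem~\ref{ptc}, and let $\tau$ be the vertex that is hard to pebble. Delete the vertices from which $\tau$ cannot be reached, and call the resulting pattern $G$. Every zigzag in $G$ is a legal play of the black pebble game, so $G$ is $p$-resistant for $p=\lfloor cq/\log q\rfloor$. The function $\Gen_{G,36}$ has a monotone circuit of size at most $Cq$ for an absolute constant $C$. By Theorem~\ref{main} with $m=18$, its formulas have size at least $2^{p-2}$, and its networks have size at least $2^{(p-2)/2}$. In particular, its depth is at least $p-2$. It remains to take $q=\lfloor N/C\rfloor$.
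\end{proof}

\subsubsection{Narrow circuits are not simulated by switching networks}

We first describe the zigzag closure of a directed path. The next lemma is known in the contexts of reversible computation \cite{LV} and of the East model \cite{CDG}. Its counting part is needed in Section~\ref{second}.

\begin{lem}\label{path}
In the directed path $1\to2\to3\to\cdots$, every $A\in\cZ_p$ can be listed as $a_1,\dots,a_r$ so that for each $i$ there is an $a'\in\{0,a_1,\dots,a_{i-1}\}$ with $0<a_i-a'\le2^{p-i}$. Consequently, all elements of $A$ are smaller than $2^p$, and
\[
|\cZ_p|\le(p+1)!\;2^{p(p-1)/2}.
\]
\end{lem}

\begin{proof}
The consequences follow from the listing. Indeed, every element is at most $\sum_{i=1}^r2^{p-i}<2^p$. Moreover, there are at most $i\,2^{p-i}$ choices for $a_i$ and at most $p+1$ choices for $r$.

We construct the listing by induction on $p$, and for fixed $p$ by induction on $r=|A|$. There is nothing to prove for $r=0$. For $r\ge1$, reverse a zigzag that ends in $A$, so that it leads from $A$ to $\emptyset$. Let $a$ be the first element of $A$ that gets removed, and let $a'$ be the largest element of $A\cup\{0\}$ below $a$.

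Until $a$ is removed, all of $A$ is present. So the steps made during this period on vertices strictly between $a'$ and $a$ form, after a shift by $a'$, a zigzag of width $p-r$. At the end of the period, either $a-1=a'$ or the vertex $a-1$ is present. By the induction on $p$, we have $a-1-a'<2^{p-r}$, that is, $a-a'\le2^{p-r}$.

Starting from $A$, we can make just these steps, remove $a$, and then undo the steps. No set along the way has more than $p$ elements, so $A\setminus\{a\}\in\cZ_p$. We list $A\setminus\{a\}$ by the induction on $r$, and append $a_r=a$.
\end{proof}

Grigni and Sipser \cite{GS95} proved the bound $\Omega(\log k\log\ell)$ on the monotone depth of $\Conn_{k,\ell}$. We obtain the corresponding bound for switching networks, together with the sharp exponent for formulas.

\begin{thm}\label{narrow}
For all $k\ge20$ and $\ell\ge4$, the smallest monotone switching network for $\Conn_{k,\ell}$ has size $\ell^{\Theta(\log k)}$. The smallest monotone formula has size $\ell^{\log k}(k\ell)^{\pm O(1)}$. The implied constants are absolute.
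\end{thm}

\begin{proof}
By Lemma~\ref{path}, the path with $\ell$ vertices is $\lfloor\log\ell\rfloor$-resistant. Theorem~\ref{main} with $\Delta=1$ gives the lower bound $(\lfloor k/2\rfloor/9)^{\lfloor\log\ell\rfloor-1}$ for formulas, and its square root for networks. For the upper bound, take an OR over the vertices of the middle layer, and recurse on both halves. This gives a formula, and hence a network, of size at most $k(2k)^{\lceil\log\ell\rceil}$.
\end{proof}

\begin{coro}\label{width}
If $w(n)\to\infty$, then some family of functions of $n$ variables has monotone circuits of polynomial size and width at most $w(n)$, but no monotone switching networks of polynomial size. For constant width there is no such family.
\end{coro}

\begin{proof}
The function $\Conn_{k,\ell}$ has a monotone circuit of width $2k+1$ with $O(k^2\ell)$ layers. It keeps the reachable vertices of the current layer in $k$ gates, accumulates those of the next layer in $k$ more, and uses one gate for an AND. For large $n$, take $k=\min\{\lfloor(w(n)-1)/2\rfloor,\lceil\log n\rceil\}$ and $\ell=\lfloor n/k^2\rfloor$, and add dummy variables. By Theorem~\ref{narrow}, networks need size $n^{\Omega(\log k)}=n^{\omega(1)}$.

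For a circuit of constant width $w$, consider the statements ``if the gates in a set $A$ of layer $i$ are true and the others are false, then the gates in a set $B$ of layer $j$ are true''. By monotonicity, such a statement is the OR, over the at most $2^w$ subsets of the middle layer, of the AND of two statements for the halves. With $\ell$ layers, this recursion gives a formula of size $\ell^{O(w)}$.
\end{proof}

\section{On Directed Connectivity}\label{second}

\subsection{Main Result}

The function $\Stcon_n$ has a variable $x_{ab}$ for each ordered pair of distinct elements of an $n$-element set that includes $s$ and $t$. It accepts the digraphs that contain a directed path from $s$ to $t$.

\begin{thm}\label{stcon}
Each of the following quantities equals $\frac12\log^2n\pm O(\log n\log\log n)$:
\begin{enumerate}
\item the monotone depth of $\Stcon_n$;
\item the logarithm of its monotone formula size;
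\item the least value of $\log(MT)$ over its monotone switching networks of size $M$ and length $T$.
\end{enumerate}
In particular, the smallest monotone switching network for $\Stcon_n$ has size between $n^{(1/4-o(1))\log n}$ and $n^{(1/2+o(1))\log n}$.
\end{thm}

Before the proof, we explain where the constant comes from. We embed a path of length proportional to $n$, so the pattern resists $p\approx\log n$. Now any vertex of the graph may be used at any position of the path. There are about $n^p\approx2^{p^2}$ sets of $p$ vertices, and the zigzag closure has only about $2^{p^2/2}$ members. The lower bound is the ratio of these two numbers.

\subsection{The Lower Bound}

\begin{lem}\label{lower}
There is an embedding scheme of a resistant pattern into $\Stcon_n$ that satisfies \eqref{eps} with $\log(1/\varepsilon)\ge\frac12\log^2n-O(\log n\log\log n)$.
\end{lem}

\begin{proof}
Assume that $n$ is large. Set $m=\lfloor(n-2)/2\rfloor$, $p=\lfloor\log(m/4)\rfloor$ and $\ell=2^p$. Let $G$ be the path $1\to\dots\to\ell$ with $\tau=\ell$, which is $p$-resistant by Lemma~\ref{path}. Let $I=[m]$, and let $\iota$ be a uniformly random injection from $U=[\ell-1]$ to $I$. Identify the $2m$ points with distinct vertices other than $s$ and $t$. The vertex $s$ is always marked. The vertex $t$, and the leftover vertex if there is one, are never marked.

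The input $X_\pi$ is the path $s\to\pi(1)\to\dots\to\pi(\ell-1)\to t$. The input $Y_y$ contains all arcs except those from a marked vertex to an unmarked one, so it is rejected. The $v$-th arc of $X_\pi$ is missing from $Y_y$ precisely if $g_v(z(\pi,y))=1$. Thus we have an embedding scheme with $\Gamma_x=V(G)$ for all $x$.

Fix $v\in V(G)$ and a set $R\subseteq I$ of size $j$. The probability that $\iota(S)=R$ is $1/\binom mj$ if $|S|=j$, and $0$ otherwise. We may assume that $j\le\ell-1$. For $|S|=j$, let $\nu(S)$ be the number of members of $\partial_v$ contained in $S$. Then $\nu(S)\le2^j$, and Lemma~\ref{boundary} gives
\[
c_{v,S}^2\le4^p\,\nu(S)^2\le4^p\,2^j\,\nu(S).
\]
A member of $\partial_v$ of size $a\le j$ is contained in $\binom{\ell-1-a}{j-a}$ sets $S$ of size $j$. Using $\binom mj\binom ja=\binom ma\binom{m-a}{j-a}$ and $\ell\le m/4$, we have
\[
\frac{\binom{\ell-1-a}{j-a}}{\binom mj}
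=\frac{\binom ja}{\binom ma}\cdot\frac{\binom{\ell-1-a}{j-a}}{\binom{m-a}{j-a}}
\le\frac{2^j\,4^{a-j}}{\binom ma}.
\]
Here $a\in\{p-1,p\}$, so $4^a\le4^p$ and $\binom ma\ge\binom m{p-1}$. The factors that depend on $j$ cancel, and
\[
\sum_{S\subseteq U}c_{v,S}^2\Pr[\iota(S)=R]\le\frac{16^p\,|\partial_v|}{\binom m{p-1}}.
\]
By Lemmas~\ref{boundary} and \ref{path}, $|\partial_v|\le2(p+1)!\,2^{p(p-1)/2}$. Also, $\binom m{p-1}\ge(m/p)^{p-1}\ge2^{p(p-1)}/p^p$. Summing over the $2^p$ vertices $v$, we see that \eqref{eps} holds with
\[
\varepsilon=2\cdot32^p\,(p+1)!\;p^p\;2^{-p(p-1)/2}=2^{-p^2/2+O(p\log p)}.
\]
Since $p=\log n-O(1)$, the lemma follows.
\end{proof}

\subsection{The Upper Bound}

Plain repeated halving gives depth about $\log^2n$. To save a factor of two, we look for an approximate midpoint of a long path in a small random set of vertices. This sampling idea is familiar from the transitive closure algorithms of Ullman and Yannakakis \cite{UY}.

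\begin{lem}\label{upper}
The function $\Stcon_n$ has a monotone formula of depth $\frac12\log^2n+O(\log n\log\log n)$ whose switching network has length at most $8n$.
\end{lem}

\begin{proof}
Let $h=\lceil\log n\rceil$, and assume that $h\ge6$. Define $\lambda_0=1$ and $\lambda_{j+1}=2\lambda_j-\lfloor\lambda_j/h\rfloor$. For $j\le h+2$,
\[
\lambda_j\ge(2-1/h)^j\ge2^j\big(1-j/(2h)\big)\ge2^j/3,
\]
so $\lambda_{h+2}\ge n$. For $0\le j\le h+1$, let $W_j$ consist of $\lceil4h^2n/\lambda_j\rceil$ vertices drawn uniformly and independently. Let $\Phi_0(a,b)$ be $x_{ab}$ if $a\ne b$, and the constant $1$ if $a=b$. Define
\[
\Phi_{j+1}(a,b)=\bigvee_{c\in W_j\cup\{a\}}\Phi_j(a,c)\wedge\Phi_j(c,b).
\]
If $\Phi_j(a,b)$ is true, then $b$ is reachable from $a$. Moreover, $\Phi_j(a,a)$ is always true, so $\Phi_j(a,b)$ implies $\Phi_{j+1}(a,b)$.

Fix a simple path $Q$ from $s$ to $t$, and consider a subpath with $\lambda$ arcs, where $\lambda_j<\lambda\le\lambda_{j+1}$. It has $2\lambda_j-\lambda+1>\lambda_j/h$ vertices that split it into two parts of at most $\lambda_j$ arcs each. The probability that $W_j$ misses all of them is at most $e^{-4h}\le n^{-4}$. There are at most $n^2$ subpaths, so with probability at least $1/2$ this happens for none of them. In that case, induction on $j$ shows that on any input containing $Q$, the formula $\Phi_j(a,b)$ is true whenever $Q$ leads from $a$ to $b$ in at most $\lambda_j$ arcs. In particular, $\Phi_{h+2}(s,t)$ is true.

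Take the OR of $n^2$ independent copies of $\Phi_{h+2}(s,t)$. It fails for a given $Q$ with probability at most $2^{-n^2}$, and there are fewer than $2^{n^2}$ simple paths. Hence some choice of the samples gives a formula for $\Stcon_n$.

We have $|W_j|\le12h^2\,2^{h-j}+1$, so passing from $\Phi_j$ to $\Phi_{j+1}$ adds $h-j+O(\log h)$ to the depth. The total depth, including the final OR, is $h^2/2+O(h\log h)$. There are $h+2$ levels of AND gates, so a simple path between the terminals of the series-parallel network has at most $2^{h+2}\le8n$ labeled edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stcon}]
Lemmas~\ref{lower} and \ref{embed} give the lower bounds for the second and third quantities, and the first quantity is at least the second. Lemma~\ref{upper} gives all three upper bounds. The last assertion follows from the third item, because $1\le T\le M$.
\end{proof}

\end{document}
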